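\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{fct}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{qst}[thm]{Question}
\newtheorem{dsc}[thm]{Discussion}
\newtheorem{clm}{Claim}[thm]

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\univ}{univ}
\DeclareMathOperator{\Th}{Th}
\newcommand{\grp}{\mathrm{groups}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\FA}{\mathfrak A}
\newcommand{\rest}{{\upharpoonright}}

\title[Groups and countable theories]{Groups and countable theories --
universal models from a universal group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that the universality problem for groups is as hard as that
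for any countable first order theory. There is a universal group in an
uncountable cardinal $\lambda$ if and only if every complete countable theory
has a universal model in $\lambda$. The only possible exceptions are certain
successor cardinals that are J\'onsson, and no such cardinal is known to be
consistent. Thus a universal group yields a universal linear order, a universal
Boolean algebra and an isometrically universal Banach space, although the class
of groups does not even have $SOP_4$. We also show that for an uncountable
limit cardinal $\lambda$, singular or not, there is a universal group in
$\lambda$ exactly when $\lambda=2^{<\lambda}$.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

This paper compares the class of all groups with the classes of models of
first order theories. A member of a class is \emph{universal} in $\lambda$ if
it has cardinality $\lambda$ and every member of cardinality $\lambda$ embeds
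into it. For groups an embedding is an injective homomorphism, and for models
of a theory it is an elementary embedding. For Banach spaces we use linear
isometries, and density in place of cardinality. Unless we say otherwise, a
\emph{theory} is a complete first order theory with infinite models in a
countable language.

All these classes have universal members in every uncountable
$\lambda=2^{<\lambda}$. In other cardinals they may behave differently, and
Shelah has used this to classify them: the fewer universal members a class can
have, the more complicated it is. The known obstructions come largely from
order. Kojman and Shelah \cite{KjSh409} proved that there is no universal
linear order in a regular $\lambda$ if $\theta^+<\lambda<2^\theta$ for some
$\theta$. They extended this to theories with the strict order property, and in
\cite{Sh500} Shelah introduced the weaker properties $SOP_n$ and showed that
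$SOP_4$ suffices.

Shelah and Usvyatsov \cite{ShUs} placed two natural classes in this hierarchy.
Banach spaces have $SOP_n$ for every $n$, so the non-existence theorem applies
to them. Groups have $SOP_3$ but not $SOP_4$. This suggested that groups might
be the tamer class, and led to the following question, which is Question 0.4(1)
of \cite{Sh1029}.

\begin{qst}\label{q:where}
How does the class of groups compare with other classes as to the existence of
universal members?
\end{qst}

Shelah gave partial answers. Groups have the oak property of \cite{DjSh710}
(see \cite{Sh820}) and the olive property \cite{Sh1029}. Each of these rules
out a universal member under suitable hypotheses of club guessing and pcf
theory, and the olive property recovers much of what was known for linear
orders. These results compare groups and orders by running parallel arguments
under the same kind of hypotheses. They give no implication between the
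existence of the two universal objects. They also need additional assumptions
when $\lambda=\mu^+<2^\mu$ with $2^{<\mu}\le\lambda$, and when $\lambda$ is
singular. For the singular case Shelah asks the following about a class
(\cite[Question 0.5]{Sh1029}); we state it for groups.

\begin{qst}\label{q:sing}
Suppose that $\theta$ is regular and
$\theta^{++}<\cf(\lambda)<\lambda<2^\theta$. Does it take more than $\lambda$
groups of cardinality $\lambda$ to embed all groups of cardinality $\lambda$?
\end{qst}

To state our answers we recall some notions.

\begin{dfn}
\begin{enumerate}
\item For a theory $T$, $\univ(\lambda,T)$ is the least size of a family of
models of $T$ of cardinality $\lambda$ such that every model of $T$ of
cardinality $\lambda$ embeds into one of them. We define
$\univ(\lambda,\grp)$ in the same way.
\item An \emph{algebra} on a cardinal $\kappa$ is a countable set of operations
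on $\kappa$ of finite positive arity. A \emph{subalgebra} is a subset closed
under these operations. The cardinal $\kappa$ is \emph{J\'onsson} if every
algebra on $\kappa$ has a proper subalgebra of cardinality $\kappa$.
\item We call $\lambda$ \emph{exceptional} if $\lambda$ is J\'onsson and
$\lambda=\mu^+<2^\mu$ for a singular strong limit cardinal $\mu$.
\end{enumerate}
\end{dfn}

Whether any successor cardinal can be J\'onsson is an old problem which, as far
as we know, is still open. Limit cardinals and successors of regular cardinals
are never exceptional, and neither is $\aleph_{\omega+1}$
(\cite[Chapter II]{Shg}).

Our answer to Question \ref{q:where} is that groups are at the very top.

\begin{thm}\label{t:main}
\begin{enumerate}
\item Let $\lambda$ be uncountable and not exceptional. There is a universal
group in $\lambda$ if and only if every theory has a universal model in
$\lambda$.
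\item Let $\lambda$ be regular, uncountable and not J\'onsson, for example the
successor of a regular cardinal. Then
\[
   \univ(\lambda,\grp)=\max\{\univ(\lambda,T): T\text{ is a theory}\}.
\]
\end{enumerate}
\end{thm}

So outside the exceptional case, every non-existence theorem for any countable
theory is also a theorem about groups. In the other direction, a universal group
produces universal linear orders, Boolean algebras, models of true arithmetic
and Banach spaces. In particular, of the two classes studied in \cite{ShUs},
the one that is lower in the $SOP_n$ hierarchy is at least as hard for
universality as the other.

Question \ref{q:sing} has a positive answer for groups, with no assumption on
cofinalities and no pcf hypothesis.

\begin{thm}\label{t:limit}
If $\theta$ is infinite and $\theta^+<\lambda<2^\theta$, then
$\univ(\lambda,\grp)\ge 2^\theta$. Hence, for an uncountable limit cardinal
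$\lambda$, there is a universal group in $\lambda$ if and only if
$\lambda=2^{<\lambda}$.
\end{thm}

Both theorems rest on one reduction, Theorem \ref{t:red}. It is easy to code a
model in a group. The difficulty is that a group $U$ of cardinality $\lambda$
may contain $2^\lambda$ such codes, overlapping in arbitrary ways, and all of
them must be decoded into a single model of cardinality $\lambda$. We use two
ideas. First, we code a model so that a consistent theory containing its
diagram can be read off from just two centralizers in $U$ and finitely many
parameters. Second, we build a J\'onsson algebra into the two subgroups being
centralized. Then every proper initial segment of either centralizer is
determined by finitely many elements of $U$. The theories are therefore
branches of a tree with only $\lambda$ nodes, and such a tree can be realized
in a model of cardinality $\lambda$.

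Our subgroups are weak relatives of the J\'onsson groups of \cite{Sh69}, but
they are much easier to construct. Apart from basic model theory and cardinal
arithmetic, we use only the following results.

\begin{fct}\label{f:known}
\begin{enumerate}
\item If $\lambda=2^{<\lambda}>\aleph_0$, then every theory has a universal
model in $\lambda$ \textup{(\cite[\S5.1]{CK})}.
\item The successor of a regular cardinal is not J\'onsson
\textup{(Tryba \cite{Tr}, and independently Woodin)}.
\item Let $\theta$ be an infinite cardinal and $\kappa=\theta^{++}$. There are
$S\subseteq\kappa$ and sets $C_\delta\subseteq\delta$ of order type $\theta$,
for $\delta\in S$, such that every club of $\kappa$ includes some $C_\delta$
\textup{(Shelah \cite{Shg}; see \cite[3.8, 3.9]{KjSh409})}.
\item There are $2^{\aleph_0}$ pairwise non-isomorphic groups with two
generators \textup{(\cite{Ne})}. Hence
$\lambda\cdot\univ(\lambda,\grp)\ge 2^{\aleph_0}$ for every infinite $\lambda$.
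\end{enumerate}
\end{fct}

\section{Groups}

\begin{ntn}
Throughout this section $\lambda$ is an uncountable cardinal. For a set
$\Omega$ of cardinality $\lambda^+$, let $P(\Omega)$ be the group of those
permutations of $\Omega$ that move at most $\lambda$ points. Permutations act
on the left, and a permutation fixes every point not mentioned in its
definition. We write $[a,b]=aba^{-1}b^{-1}$. For subsets $V,A$ of a group,
$C_V(A)$ is the set of elements of $V$ that commute with every element of $A$.
\end{ntn}

We begin with a version of the commutator trick of B.~H.~Neumann and
H.~Neumann \cite{NN}. Part (2) is well known; compare \cite{Ga}.

\begin{prp}\label{p:words}
There are group words $W$ and $W_n$ \textup($n<\omega$\textup) such that the
following hold whenever $|\Omega|=\lambda^+$.
\begin{enumerate}
\item Given $h_{\alpha,\beta}\in P(\Omega)$ for $\alpha,\beta<\lambda$, there
are quadruples $\bar u_\alpha$ in $P(\Omega)$ with
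$W(\bar u_\alpha,\bar u_\beta)=h_{\alpha,\beta}$ for all $\alpha,\beta<\lambda$.
\item Given $h_n\in P(\Omega)$ for $n<\omega$, there is a triple $\bar u$ in
$P(\Omega)$ with $W_n(\bar u)=h_n$ for all $n$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $D$ be an abelian group of cardinality at most $\lambda$, and let
$h_{\alpha,\beta}\in P(\Omega)$ for $\alpha,\beta\in D$. Choose
$Y\subseteq\Omega$ of cardinality $\lambda$ containing every point moved by
some $h_{\alpha,\beta}$. Identify a subset of $\Omega$ containing $Y$ with
$Y\times\mathbb Z\times D\times D$, so that $y\in Y$ becomes $(y,0,0,0)$.
Define
\begin{align*}
a_\alpha(y,k,\alpha,\eta)&=(h_{\alpha,\eta}(y),k,\alpha,\eta)
     &&\text{for }k\ge0,\\
b_\beta(y,k,\xi,\beta)&=(y,k+1,\xi,\beta),\\
p_\alpha(y,k,\xi,\eta)&=(y,k,\xi-\alpha,\eta),\\
q_\beta(y,k,\xi,\eta)&=(y,k,\xi,\eta-\beta).
\end{align*}
Both $a_\alpha$ and $b_\beta$ preserve each block
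$Y\times\mathbb Z\times\{\xi\}\times\{\eta\}$, and one of them is trivial on it
unless $(\xi,\eta)=(\alpha,\beta)$. On that block
$b_\beta a_\alpha^{-1}b_\beta^{-1}$ acts as $h_{\alpha,\beta}^{-1}$ on the
layers $k\ge1$ and trivially on the others. So $[a_\alpha,b_\beta]$ acts as
$h_{\alpha,\beta}$ on layer $0$ of that block and fixes everything else. Hence
\[
   h_{\alpha,\beta}
   =(p_\alpha q_\beta)\,[a_\alpha,b_\beta]\,(p_\alpha q_\beta)^{-1}.
\]
For (1), let $D$ have universe $\lambda$ and put
$\bar u_\alpha=(a_\alpha,b_\alpha,p_\alpha,q_\alpha)$. For (2), let
$D=\mathbb Z$, let $h_{0,n}=h_n$ for $n\ge0$, and let the other
$h_{\alpha,\beta}$ be trivial. Since $p_0=1$, $q_n=q_1^n$ and
$b_n=q_1^{-n}b_0q_1^n$, we can take $\bar u=(a_0,b_0,q_1)$.
\end{proof}

In any group, we call a triple $\bar u$ a \emph{code} for the sequence
$\langle W_n(\bar u):n<\omega\rangle$, and also for the range of this sequence.
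Embeddings preserve codes, and a group of cardinality $\lambda$ has only
$\lambda$ triples. This will spare us the assumption
$\lambda^{\aleph_0}=\lambda$.

\begin{prp}\label{p:system}
Let $\FA$ be an algebra on $\lambda$ and let $|\Omega|=\lambda^+$. For
$\alpha<\lambda$, let $A_\alpha$ be a countable subset of $P(\Omega)$ and let
$B_\alpha$ be a countable set of automorphisms of $P(\Omega)$. Then there are
countable subgroups $H_\alpha\supseteq A_\alpha$ of $P(\Omega)$ such that:
\begin{enumerate}
\item for every subgroup $Q$ of $P(\Omega)$, the set
$\{\alpha<\lambda:H_\alpha\subseteq Q\}$ is a subalgebra of $\FA$;
\item $b(H_\beta)\subseteq\gen{H_\alpha,H_\beta}$ for all
$\alpha,\beta<\lambda$ and $b\in B_\alpha$.
\end{enumerate}
\end{prp}

\begin{proof}
Fix an injection of $\lambda^2$ into $\lambda$. Every finitary operation on
$\lambda$ is a unary operation composed with an iterate of this injection. So
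there is a countable set $\mathcal F$ of binary operations such that every set
closed under $\mathcal F$ is a subalgebra of $\FA$.

Let $H^0_\alpha=\gen{A_\alpha}$. Given the countable groups $H^n_\alpha$,
enumerate, for each $\alpha,\beta<\lambda$, the set
\[
   \bigcup_{F\in\mathcal F}H^n_{F(\alpha,\beta)}\ \cup\
   \bigcup_{b\in B_\alpha}b(H^n_\beta)
\]
as $\{h^m_{\alpha,\beta}:m<\omega\}$. For each $m$, Proposition
\ref{p:words}(1) gives tuples $\bar u^m_\alpha$ with
$W(\bar u^m_\alpha,\bar u^m_\beta)=h^m_{\alpha,\beta}$. Let $H^{n+1}_\alpha$ be
generated by $H^n_\alpha$ and the tuples $\bar u^m_\alpha$, $m<\omega$.
Finally let $H_\alpha=\bigcup_nH^n_\alpha$. Then $\gen{H_\alpha,H_\beta}$
includes $H_{F(\alpha,\beta)}$ for every $F\in\mathcal F$, which gives (1), and
it includes $b(H_\beta)$ for every $b\in B_\alpha$.
\end{proof}

We can now prove the reduction.

\begin{thm}\label{t:red}
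Let $T$ be a theory and let $\aleph_0<\kappa\le\lambda$, where $\kappa$ is
regular and not J\'onsson. One can assign
\begin{itemize}
\item to each model $M$ of $T$ of cardinality $\kappa$, a group $G(M)$ of
cardinality $\lambda$, and
\item to each group $U$ of cardinality $\lambda$, a model $N(U)$ of $T$ of
cardinality $\lambda$,
\end{itemize}
so that if $G(M)$ embeds into $U$, then $M$ embeds elementarily into $N(U)$.
\end{thm}

\begin{proof}
Let $L$ be the language of $T$, with variables $v_i$, $i<\omega$.

\begin{clm}\label{c:alg}
There is an algebra $\FA$ on $\lambda$ with the following properties.
\begin{enumerate}
\item If $X$ is a subalgebra and $|X\cap\kappa|=\kappa$, then
$\kappa\subseteq X$.
\item Let $\nu$ be regular, $\kappa<\nu\le\lambda$, and let $\mathcal X$ be a
family of fewer than $\nu$ subalgebras. Then there is $\delta<\nu$ such that
every $X\in\mathcal X$ with $\delta\in X$ includes $\kappa$.
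\end{enumerate}
\end{clm}

\begin{proof}
Take operations on $\kappa$ witnessing that $\kappa$ is not J\'onsson, and
extend them arbitrarily to $\lambda$. This gives (1). For each $\delta<\lambda$
of cofinality $\kappa$ fix a cofinal $e_\delta\subseteq\delta$ of order type
$\kappa$. Add a binary operation that maps $(\delta,\alpha)$ to
$\otp(e_\delta\cap\alpha)$ for all such $\delta$ and all $\alpha<\delta$.

For (2), choose $\delta<\nu$ of cofinality $\kappa$ such that, for each
$X\in\mathcal X$, $\delta$ lies above all of $X\cap\nu$ if this set is bounded
in $\nu$, and $\delta$ is a limit point of $X$ otherwise. This is possible
because the requirements hold on a club of $\nu$. If $\delta\in X\in\mathcal X$,
then $X\cap\delta$ is unbounded in $\delta$. The added operation shows that
$X\cap\kappa$ is unbounded in $\kappa$, and (1) applies.
\end{proof}

\emph{The group $G(M)$.}
Apply Proposition \ref{p:system} to $\FA$, with the $A_\alpha$ pairwise
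distinct singletons and the $B_\alpha$ empty. Call the resulting groups
$K_\alpha$. For $Y\subseteq\lambda$ let $\Gamma_Y=\gen{K_\alpha:\alpha\in Y}$,
and let $\Gamma=\Gamma_\lambda$. Then $|\Gamma_\kappa|=\kappa$ and
$|\Gamma|=\lambda$. From now on we regard $\Gamma$ as an abstract group. Given
$M$, we may assume that its universe is $\Gamma_\kappa$, and we choose
$M^+\succeq M$ with universe $\Gamma$. No connection between the structure of
$M^+$ and the multiplication of $\Gamma$ is required.

Let $\Sigma$ be the group of all sequences $x\in\Gamma^\omega$ with $x_i=1$ for
all but finitely many $i$. For $a\in\Gamma$, let $a^{(i)}\in\Sigma$ have $a$ in
place $i$ and $1$ elsewhere. For an $L$-formula $\varphi$ put
\[
   \Sigma_\varphi=\{x\in\Sigma: M^+\models\varphi
   \text{ when each $v_i$ is interpreted as }x_i\}.
\]
Let $\Omega$ be a set of cardinality $\lambda^+$ that contains
$\Sigma\times\{0,1,2\}$ and one more distinguished point $\infty$. We identify
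$g\in\Sigma$ with the permutation $(x,j)\mapsto(gx,j)$, and $a\in\Gamma$ with
$a^{(0)}$. Thus $\Gamma\le\Sigma\le P(\Omega)$. Let $\sigma_i$ be the
permutation that sends $(x,j)$ to $(x',j)$, where $x'$ is $x$ with places $0$
and $i$ exchanged. Then $a^{(i)}=\sigma_ia\sigma_i^{-1}$.

For $X\subseteq\Sigma$ and a permutation $\pi$ of $\{0,1,2\}$, let $\pi_X$ send
$(x,j)$ to $(x,\pi(j))$ for $x\in X$. Define
\[
   s_\varphi=(0\,1)_{\Sigma_{\neg\varphi}},\qquad
   t_\varphi=(1\,2)_{\Sigma_\varphi},\qquad
   c=[(0\,1),(1\,2)]_\Sigma ,
\]
and let $w$ be the transposition of $(1_\Sigma,0)$ and $\infty$. List the
elements $c$, $w$, $\sigma_i$, $s_\varphi$ as a sequence $\bar p$ of length
$\omega$, in an order that does not depend on $M$.

Let $\Omega_0=\Omega\setminus((\Sigma\times\{0\})\cup\{\infty\})$. The subgroup
$P(\Omega_0)$ of $P(\Omega)$ contains every $t_\varphi$, is normalized by
$\Sigma$, and commutes with $w$. Apply Proposition \ref{p:system} to $\FA$ and
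$\Omega_0$, letting each $A_\alpha$ be the set of all the $t_\varphi$, and
letting $B_\alpha$ consist of the conjugations by $a^{(i)}$ for $a\in K_\alpha$
and $i<\omega$. We get countable groups $H_\alpha\le P(\Omega_0)$. For
$Y\subseteq\lambda$ let $\Delta_Y=\gen{H_\alpha:\alpha\in Y}$.

Let $G(M)$ be the subgroup of $P(\Omega)$ generated by a code for $\bar p$, a
code for each $K_\alpha$ and a code for each $H_\alpha$. These codes exist by
Proposition \ref{p:words}(2). The group $G(M)$ has cardinality $\lambda$, and
it contains $\bar p$, $\Sigma$ and $\Delta_\lambda$.

\begin{clm}\label{c:rel}
Let $\emptyset\ne Y\subseteq\lambda$. The following hold in $G(M)$.
\begin{enumerate}
\item If $a,b\in\Gamma$ and $i\neq j$, then $a^{(i)}$ commutes with $b^{(j)}$.
\item If $a\in\Gamma$, then $a^{(i)}$ commutes with $c$, and with $s_\varphi$
whenever $v_i$ is not free in $\varphi$.
\item If $a\in\Gamma_Y$, then $a^{(i)}$ normalizes $\Delta_Y$.
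\item $w$ commutes with $\Delta_Y$, but not with $c$.
\item If $g\in\Sigma_\varphi$, then $gwg^{-1}$ commutes with $s_\varphi$.
\item If $\varphi_1\wedge\dots\wedge\varphi_n$ is inconsistent with $T$, then
$c\in\gen{s_{\varphi_1},\dots,s_{\varphi_n},\Delta_Y}$.
\end{enumerate}
\end{clm}

\begin{proof}
(1) is clear. For (2), note that $g\in\Sigma$ commutes with $\pi_X$ whenever
$gX=X$. (3) follows from Proposition \ref{p:system}(2), since each $K_\alpha$
is closed under inverses. For (4), recall that $\Delta_Y\le P(\Omega_0)$, while
$[(0\,1),(1\,2)]$ is a $3$-cycle, so that $c$ moves $(1_\Sigma,0)$ and fixes
$\infty$. For (5), $gwg^{-1}$ is the transposition of $(g,0)$ and $\infty$, and
$s_\varphi$ fixes both points.

For (6), let $\psi_k=\neg\varphi_k\wedge\bigwedge_{l<k}\varphi_l$. The sets
$\Sigma_{\psi_k}$ are disjoint and cover $\Sigma$, and
$\Sigma_{\psi_k}\subseteq\Sigma_{\neg\varphi_k}$. So
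$[s_{\varphi_k},t_{\psi_k}]=[(0\,1),(1\,2)]_{\Sigma_{\psi_k}}$, and the product
of these commutators is $c$. Each $t_{\psi_k}$ belongs to $\Delta_Y$.
\end{proof}

\emph{Reading a theory from two centralizers.}
Let $V$ be any group and let $Z,Z'\subseteq V$. Let $\bar p$ be any
$\omega$-sequence in $V$, whose entries we name $c$, $w$, $\sigma_i$,
$s_\varphi$ according to the order fixed above. For $y\in V$ write
$y^{(i)}=\sigma_iy\sigma_i^{-1}$. Call $y$ \emph{admissible} if:
\begin{enumerate}
\item[(a)] $y$ commutes with $Z$, and $\sigma_i^{-1}y^{(j)}\sigma_i\in Z$
whenever $i\ne j$;
\item[(b)] each $y^{(i)}$ commutes with $c$, and with $s_\varphi$ whenever
$v_i$ is not free in $\varphi$;
\item[(c)] each $y^{(i)}$ normalizes $Z'$.
\end{enumerate}
If $y,z$ are admissible and $i\ne j$, then by (a) $y$ commutes with
$\sigma_i^{-1}z^{(j)}\sigma_i$. That is,
\begin{equation}\label{e:comm}
   y^{(i)}\text{ commutes with }z^{(j)}. \tag{$*$}
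\end{equation}

Let $L(V)$ be $L$ with the elements of $V$ added as constants. A
\emph{presentation} of an $L(V)$-sentence $\chi$ is obtained as follows. List
the constants from $V$ that occur in $\chi$ as $\langle y_i:i\in I\rangle$,
without repetitions, where $I\subseteq\omega$ is finite and no $v_i$ with
$i\in I$ occurs in $\chi$. Replace each $y_i$ by $v_i$ to get an $L$-formula
$\varphi$. We say that the presentation \emph{passes} if all the $y_i$ are
admissible and
\[
   gwg^{-1}\text{ commutes with }s_\varphi,
   \qquad\text{where } g=\prod_{i\in I}y_i^{(i)}.
\]
By \eqref{e:comm} the order of the factors does not matter. Let
$\Theta(V,\bar p,Z,Z')$ be the set of $L(V)$-sentences all of whose
presentations pass.

\begin{clm}\label{c:theory}
Suppose that $G(M)\le U$, that $V$ is a subgroup of $U$ containing the sequence
$\bar p$ of $G(M)$, and that $\emptyset\ne Y\subseteq\lambda$. Then
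\[
   \Theta=\Theta\bigl(V,\bar p,C_V(\Gamma_Y),C_V(\Delta_Y)\bigr)
\]
is consistent with $T$. It contains every sentence with constants from
$\Gamma_Y\cap V$ that is true in $M^+$.
\end{clm}

\begin{proof}
By Claim \ref{c:rel}(1)--(3), every element of $\Gamma_Y\cap V$ is admissible.
If a sentence with such constants is true in $M^+$, then each of its
presentations has $g\in\Sigma_\varphi$, and so passes by Claim \ref{c:rel}(5).

For consistency, let $\chi_1,\dots,\chi_n\in\Theta$. List all their constants
from $V$ as $\langle y_i:i\in I\rangle$, without repetitions, so that no $v_i$
with $i\in I$ occurs in any $\chi_k$. This gives a presentation of each
$\chi_k$, with index set $I_k\subseteq I$ and formula $\varphi_k$. All the
$y_i$ are admissible. Put
\[
   g=\prod_{i\in I}y_i^{(i)},\qquad
   g_k=\prod_{i\in I_k}y_i^{(i)},\qquad
   h_k=\prod_{i\in I\setminus I_k}y_i^{(i)} .
\]
By \eqref{e:comm}, $g=h_kg_k$. The element $g_kwg_k^{-1}$ commutes with
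$s_{\varphi_k}$ because $\chi_k\in\Theta$, and $h_k$ commutes with
$s_{\varphi_k}$ by (b). Hence $gwg^{-1}$ commutes with every $s_{\varphi_k}$.
Also $w\in C_V(\Delta_Y)$, so by (c) $gwg^{-1}$ commutes with $\Delta_Y$.

Suppose that $T\cup\{\chi_1,\dots,\chi_n\}$ is inconsistent. Then
$\varphi_1\wedge\dots\wedge\varphi_n$ is inconsistent with $T$, so $gwg^{-1}$
commutes with $c$ by Claim \ref{c:rel}(6). By (b), $g$ commutes with $c$.
Therefore $w$ commutes with $c$, contrary to Claim \ref{c:rel}(4).
\end{proof}

Now fix a group $U$ with universe $\lambda$. To define $N(U)$ we count the
theories that arise from all models $M$ and all embeddings of $G(M)$ into $U$.
When we discuss one such embedding, we identify $G(M)$ with its image. For
$z\in U$, the sets
\[
   X_z=\{\alpha<\lambda:z\text{ commutes with }K_\alpha\},\qquad
   X'_z=\{\alpha<\lambda:z\text{ commutes with }H_\alpha\}
\]
are then subalgebras of $\FA$. This is Proposition \ref{p:system}(1), applied
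to the centralizers of $z$ in $\Gamma$ and in $\Delta_\lambda$.

\medskip
\emph{Case 1: $\kappa<\lambda$.}
Fix an increasing chain $\langle V_i:i<\cf(\lambda)\rangle$ of subgroups of
cardinality less than $\lambda$, with union $U$. Suppose that $G(M)\le U$.

First we find $i$ with $\Gamma_\kappa\subseteq V_i$. This is immediate if
$\cf(\lambda)>\kappa$. Otherwise apply Claim \ref{c:alg}(2), with
$\nu=\kappa^+$, to the subalgebras $\{\alpha:K_\alpha\subseteq V_i\}$ for
$i<\cf(\lambda)$, and get an ordinal $\varepsilon$. Some $V_i$ contains a code
for $K_\varepsilon$, and so includes $K_\varepsilon$. By the choice of
$\varepsilon$ it includes $K_\alpha$ for all $\alpha<\kappa$. Increasing $i$,
we may assume that $V=V_i$ also contains a code for $\bar p$.

Next apply Claim \ref{c:alg}(2), with $\nu=(|V|+\kappa)^+\le\lambda$, to the
subalgebras $X_z$ and $X'_z$ for $z\in V$. We get $\delta$ such that, for
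$Y=\kappa\cup\{\delta\}$,
\[
   C_V(\Gamma_Y)=C_V(K_\delta),\qquad C_V(\Delta_Y)=C_V(H_\delta).
\]
So the set $\Theta$ of Claim \ref{c:theory} is determined by $i$ and by three
triples from $U$, namely codes for $\bar p$, $K_\delta$ and $H_\delta$. It is
consistent with $T$ and contains the elementary diagram of $M$, because
$\Gamma_\kappa\subseteq\Gamma_Y\cap V$.

As $M$ and the embedding vary, at most $\lambda$ sets $\Theta$ arise. For each
of them choose a model of $T\cup\Theta$ of cardinality $\lambda$. Since $T$ is
complete, the $L$-reducts of these models all embed elementarily into one model
of cardinality $\lambda$. This model is $N(U)$.

\medskip
\emph{Case 2: $\kappa=\lambda$.}
Fix an enumeration $\langle\chi_\varepsilon:\varepsilon<\lambda\rangle$ of the
$L(\lambda)$-sentences. For a set $\Phi$ of such sentences and
$\gamma<\lambda$, let $\Phi\rest\gamma$ be the set of $L(\gamma)$-sentences in
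$\Phi$. Suppose that $G(M)\le U$, and put
\[
   Z=C_U(\Gamma),\qquad Z'=C_U(\Delta_\lambda),\qquad
   \Theta=\Theta(U,\bar p,Z,Z').
\]
By Claim \ref{c:theory}, $T\cup\Theta$ is consistent and contains the
elementary diagram of $M$. Extend it to a complete set $\Phi$ in $\lambda$
steps. At step $\varepsilon$ add $\chi_\varepsilon$ if this keeps the set
consistent, and add $\neg\chi_\varepsilon$ otherwise.

\begin{clm}\label{c:tree}
As $M$, the embedding and $\gamma<\lambda$ vary, there are at most $\lambda$
sets $\Phi\rest\gamma$.
\end{clm}

\begin{proof}
Fix $M$, the embedding and $\gamma$. Since $\lambda$ is regular and
uncountable, each of the following holds for a club of $\delta<\lambda$, so we
can choose $\delta\ge\gamma$ satisfying all three.
\begin{enumerate}
\item[(i)] $\delta$ contains the entries of $\bar p$ and is the universe of an
elementary substructure of $(U,Z,Z')$. Write $V$ for the subgroup of $U$ with
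universe $\delta$.
\item[(ii)] The $L(\delta)$-sentences are exactly the $\chi_\varepsilon$ with
$\varepsilon<\delta$.
\item[(iii)] Every $L(\delta)$-sentence that follows from $T\cup\Theta$ already
follows from $T\cup(\Theta\rest\delta)$.
\end{enumerate}
Admissibility is a conjunction of first order conditions with parameters from
$\bar p$. So (i) gives
\[
   \Theta\rest\delta=\Theta(V,\bar p,Z\cap V,Z'\cap V).
\]
By (ii) and (iii), the first $\delta$ steps of the completion make the same
choices whether we start from $T\cup\Theta$ or from
$T\cup(\Theta\rest\delta)$. So $\delta$ and $\Theta\rest\delta$ determine
$\Phi\rest\delta$.

If $z\notin Z$, then $X_z$ is a proper subalgebra of $\FA$, and so
$|X_z|<\lambda$ by Claim \ref{c:alg}(1). In the same way $|X'_z|<\lambda$ if
$z\notin Z'$. By regularity there is $\alpha<\lambda$ that belongs to no $X_z$
with $z\in V\setminus Z$ and to no $X'_z$ with $z\in V\setminus Z'$. Then
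\[
   Z\cap V=C_V(K_\alpha),\qquad Z'\cap V=C_V(H_\alpha).
\]
So $\Phi\rest\gamma$ is determined by $\gamma$, $\delta$ and three triples from
$U$, namely codes for $\bar p$, $K_\alpha$ and $H_\alpha$.
\end{proof}

Let $\mathcal T$ be the set of all the $\Phi\rest\gamma$ counted in the claim.
We view $\Phi\rest\gamma$ as the complete type of a sequence of length
$\gamma$. Then $\mathcal T$ is a tree of types, closed under restriction. Let
$\mathfrak C$ be a $\lambda^+$-saturated model of $T$. By induction on
$\gamma<\lambda$ choose, for every $\tau\in\mathcal T$ of length $\gamma+1$, an
element $d_\tau\in\mathfrak C$ such that
\[
   \langle d_{\tau\rest(\beta+1)}:\beta\le\gamma\rangle
   \text{ realizes }\tau .
\]
This is possible: by the induction hypothesis and the finite character of
types, $\langle d_{\tau\rest(\beta+1)}:\beta<\gamma\rangle$ realizes
$\tau\rest\gamma$, and saturation then gives $d_\tau$.

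Let $N(U)\preceq\mathfrak C$ have cardinality $\lambda$ and contain all the
$d_\tau$. If $G(M)\le U$ and $\Phi$ is as above, then
$\langle d_{\Phi\rest(\beta+1)}:\beta<\lambda\rangle$ realizes $\Phi$ in
$N(U)$. Since $\Phi$ contains the elementary diagram of $M$, the model $M$
embeds elementarily into $N(U)$.
\end{proof}

\begin{cor}\label{c:max}
There is a theory $T_0$ such that $\univ(\lambda,\grp)\le\univ(\lambda,T_0)$
for every uncountable $\lambda$. If $\lambda$ is also regular and not
J\'onsson, then $\univ(\lambda,T)\le\univ(\lambda,\grp)$ for every theory $T$.
\end{cor}

\begin{proof}
The second statement is Theorem \ref{t:red} with $\kappa=\lambda$. For the
first, let $T_0$ be the theory of the direct sum of all finitely presented
groups. If a finite system of equations and inequations has a solution in some
group, then it has one in the group presented by its equations. So by
compactness every group of cardinality $\lambda$ is a subgroup of a model of
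$T_0$ of cardinality $\lambda$.
\end{proof}

This proves Theorem \ref{t:main}(2).

\begin{dsc}
The proof in \cite{ShUs} that groups do not have $SOP_4$ amalgamates four
finitely generated pieces around a cycle. Such an argument concerns the
quantifier free type of a pair of finite tuples. It puts no restriction on the
inclusion of one centralizer in another, which is a transitive relation and
involves all the elements of $U$. The J\'onsson algebra is what lets us use
relations of this kind while keeping the number of parameters down to
$\lambda$.
\end{dsc}

\section{Limit cardinals}

Case 1 of Theorem \ref{t:red} puts no restriction on $\lambda$ beyond
$\lambda>\kappa$. To use it we need many structures of cardinality $\kappa$
such that no structure of cardinality $\lambda$ contains them all. The next
proposition adapts the invariants of \cite{KjSh409}. Shelah \cite{Sh1162} has
already found a countable theory with no universal model in any singular
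$\lambda<2^{<\lambda}$, and we claim no novelty for the proposition. We include
a proof because we need the version for models of cardinality $\theta^{++}$.

\begin{prp}\label{p:count}
Let $\theta$ be infinite and $\kappa=\theta^{++}$. There are structures
$M_r=(\kappa,<,R_r)$, for $r\subseteq\theta$, with $R_r$ binary, such that for
every structure $N$ of cardinality $\lambda\ge\kappa$ there are at most
$\lambda$ sets $r$ for which $M_r$ embeds elementarily into $N$.
\end{prp}

\begin{proof}
Take $\langle C_\delta:\delta\in S\rangle$ from Fact \ref{f:known}(3), and let
$C_\delta(i)$ be the $i$th element of $C_\delta$. Let $<$ be the usual order
and let
\[
   R_r=\{(\delta,C_\delta(i+1)):\delta\in S,\ i\in r\}.
\]
Let $N=(\lambda,<_N,R^N)$. For each ordinal $\gamma\le\lambda$ of cofinality
$\kappa$, fix an increasing continuous sequence
$\langle\gamma_\xi:\xi<\kappa\rangle$ with limit $\gamma$.

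Suppose that $f:M_r\to N$ is elementary. For $\xi\le\kappa$ let
\[
   J_\xi=\{x\in N:x\le_Nf(\alpha)\text{ for some }\alpha<\xi\},
\]
and let $J=J_\kappa$. Then $(J,<_N)$ is a linear order of cofinality $\kappa$.
Let $\gamma\le\lambda$ be the least ordinal such that $J\cap\gamma$ is cofinal
in $(J,<_N)$. It is a limit ordinal, since $J$ has no last element. We have
$\cf(\gamma)\ge\kappa$, since a union of fewer than $\kappa$ bounded subsets of
$J$ is bounded. We have $\cf(\gamma)\le\kappa$, since $J\cap\gamma$ has a
$<_N$-cofinal subset of cardinality $\kappa$, and by minimality this subset is
unbounded in the ordinal $\gamma$.

Each $J\cap\gamma_\xi$ is $<_N$-bounded by some $f(\alpha)$, and each
$f(\alpha)$ is $<_N$-below an element of some $J\cap\gamma_\xi$. So there is a
club $E\subseteq\kappa$ such that $J\cap\gamma_\xi$ is a cofinal subset of
$J_\xi$ for every $\xi\in E$. Choose $\delta\in S$ with $C_\delta\subseteq E$,
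and let $u=f(\delta)$. For $\xi\in C_\delta$ we have
$J\cap\gamma_\xi=\{y\in\gamma_\xi:y<_Nu\}$, and therefore
\[
   J_\xi=\{x\in N:x\le_Ny<_Nu\text{ for some }y\in\gamma_\xi\}.
\]
Thus the triple $(\gamma,\delta,u)$ determines $J_\xi$ for every
$\xi\in C_\delta$.

It also determines $r$. Let $i<\theta$, $\xi=C_\delta(i+1)$ and
$\xi'=C_\delta(i+2)$. We check that
\[
   i\in r\iff R^N(u,x)\text{ holds for some }x\in J_{\xi'}\setminus J_\xi .
\]
If $i\in r$, take $x=f(\xi)$. If $i\notin r$, then in $M_r$ no $x$ strictly
between $C_\delta(i)$ and $\xi'$ satisfies $R_r(\delta,x)$. By elementarity no
$x$ strictly between $f(C_\delta(i))$ and $f(\xi')$ satisfies $R^N(u,x)$, and
this interval includes $J_{\xi'}\setminus J_\xi$. There are only $\lambda$
triples $(\gamma,\delta,u)$, so we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limit}]
Let $\theta^+<\lambda<2^\theta$ and $\kappa=\theta^{++}$. Then
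$\kappa\le\lambda$, and $\kappa$ is not J\'onsson by Fact \ref{f:known}(2). Let
$\mathcal U$ be a family of groups witnessing the value of
$\univ(\lambda,\grp)$. Apply Theorem \ref{t:red} to each of the theories
$\Th(M_r)$, of which there are at most $2^{\aleph_0}$. We get at most
$|\mathcal U|\cdot2^{\aleph_0}$ structures of cardinality $\lambda$ such that
every $M_r$ embeds elementarily into one of them. By Proposition \ref{p:count}
and Fact \ref{f:known}(4),
\[
   2^\theta\le|\mathcal U|\cdot2^{\aleph_0}\cdot\lambda
   =|\mathcal U|\cdot\lambda .
\]
As $\lambda<2^\theta$, we get $|\mathcal U|\ge2^\theta$.

If $\lambda$ is an uncountable limit cardinal and $2^{<\lambda}>\lambda$, then
$\theta^+<\lambda<2^\theta$ for some infinite $\theta$, so there is no
universal group in $\lambda$. If $\lambda=2^{<\lambda}$, there is one by Fact
\ref{f:known}(1) and Corollary \ref{c:max}.
\end{proof}

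\begin{proof}[Proof of Theorem \ref{t:main}\textup{(1)}]
If $T_0$ has a universal model in $\lambda$, then there is a universal group in
$\lambda$ by Corollary \ref{c:max}.

Conversely, suppose that there is a universal group in $\lambda$ and that some
theory has no universal model in $\lambda$. We show that $\lambda$ is
exceptional. By Fact \ref{f:known}(1) there is $\mu<\lambda$ with
$2^\mu>\lambda$. By Theorem \ref{t:limit}, $\lambda=\mu^+$ and
$2^\theta\le\lambda$ for all $\theta<\mu$. By Corollary \ref{c:max}, $\lambda$
is J\'onsson, so $\mu$ is singular by Fact \ref{f:known}(2). Suppose that $\mu$
is not a strong limit. Then $2^\theta\in\{\mu,\mu^+\}$ for all large
$\theta<\mu$, so $2^{<\mu}=2^\theta$ for some $\theta$ with
$\cf(\mu)\le\theta<\mu$. But then
$2^\mu=(2^{<\mu})^{\cf(\mu)}=2^\theta\le\lambda$, a contradiction.
\end{proof}

The restriction to countable languages can be relaxed.

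\begin{cor}
Suppose that $\lambda$ is uncountable and not exceptional, and that there is a
universal group in $\lambda$. Let $T$ be a complete first order theory with
infinite models, in a language $L$ of any size with $\lambda^{|L|}=\lambda$.
Then $T$ has a universal model in $\lambda$.
\end{cor}

\begin{proof}
We may assume that $L$ is relational. Given $M\models T$ of cardinality
$\lambda$, choose distinct elements $m_Q\in M$ for $Q\in L$. Let $M'$ have the
same universe as $M$ and the relations
\[
   R_n=\{(m_Q,\bar a):Q\text{ is $n$-ary and }M\models Q(\bar a)\},
   \qquad n<\omega .
\]
By Theorem \ref{t:main}, fix a universal model in $\lambda$ for each theory in
the language $\{R_n:n<\omega\}$. There are at most $2^{\aleph_0}$ of these, and
$2^{\aleph_0}\le\lambda$ by Fact \ref{f:known}(4). Then $M'$ embeds
elementarily into one of them, and the images of the $m_Q$ turn it into an
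$L$-structure into which $M$ embeds elementarily. At most
$\lambda^{|L|}=\lambda$ models of $T$ arise in this way, and they all embed
into a single one of cardinality $\lambda$.
\end{proof}

\section{Banach spaces}

We can now compare the two classes of \cite{ShUs}.

\begin{thm}\label{t:banach}
Suppose that $\lambda$ is uncountable and not exceptional, and that there is a
universal group in $\lambda$. Then there is a Banach space of density $\lambda$
into which every Banach space of density at most $\lambda$ embeds linearly and
isometrically. This holds over $\mathbb R$ and over $\mathbb C$.
\end{thm}

\begin{proof}
Let $\mathbb K$ be $\mathbb Q$ in the real case and $\mathbb Q(i)$ in the
complex case. Consider the language of vector spaces over $\mathbb K$ with
unary predicates $B_q$ for positive rational $q$. In a normed space, interpret
$B_q(x)$ as $\|x\|\le q$.

For each theory $T$ of a nonzero normed $\mathbb K$-space, let $N_T$ be a
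universal model of $T$ in $\lambda$, as given by Theorem \ref{t:main}. For
$x\in N_T$ put $\|x\|=\inf\{q:B_q(x)\}\in[0,\infty]$. The axioms of a seminorm
are expressed by first order sentences about the $B_q$, so the elements with
$\|x\|<\infty$ form a seminormed $\mathbb K$-space. Dividing by the null vectors
and completing, we obtain a Banach space $E_T$ of density at most $\lambda$.
There are at most $2^{\aleph_0}\le\lambda$ theories $T$, so the $c_0$-sum $E$
of the spaces $E_T$ has density at most $\lambda$.

Let $X$ be a Banach space of density $\lambda$, and let $X_0$ be a dense
$\mathbb K$-subspace of cardinality $\lambda$. For $T=\Th(X_0)$, an elementary
embedding of $X_0$ into $N_T$ is $\mathbb K$-linear and preserves norms. It
therefore extends to a linear isometry of $X$ into $E_T\subseteq E$. A space of
smaller density is a subspace of one of density $\lambda$.
\end{proof}

For $C^*$-algebras, which contain enough groups, the implication can be
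reversed.

\begin{cor}
Let $\lambda=\lambda^{\aleph_0}$ be infinite and not exceptional, for example
$\lambda=2^{\aleph_0}$. The following are equivalent.
\begin{enumerate}
\item There is a universal group in $\lambda$.
\item Every theory has a universal model in $\lambda$.
\item There is a $C^*$-algebra of density $\lambda$ into which every
$C^*$-algebra of density $\lambda$ embeds.
\end{enumerate}
\end{cor}

\begin{proof}
(1) and (2) are equivalent by Theorem \ref{t:main}. To get (3) from (1), repeat
the proof of Theorem \ref{t:banach} with multiplication and involution added to
the language. Conversely, let $A$ be as in (3). The unitary group $U$ of its
unitization has cardinality at most $\lambda^{\aleph_0}=\lambda$. A group $G$
of cardinality $\lambda$ is a group of unitaries in its reduced $C^*$-algebra,
which has density $\lambda$. If $j$ embeds this algebra into $A$, then
$g\mapsto j(g)+1-j(1)$ embeds $G$ into $U$.
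\end{proof}

\begin{dsc}
Two things are not settled here. The first is the exceptional case of Theorem
\ref{t:main}(1). It is empty if no successor cardinal is J\'onsson, but our
proof of Claim \ref{c:tree} does use a J\'onsson algebra on $\lambda$ itself.
The second is the converse of Theorem \ref{t:banach}. We do not know whether a
universal Banach space of density $\lambda$ yields a universal group in
$\lambda$, or whether groups can be strictly harder than Banach spaces.
\end{dsc}

\end{document}
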